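# Finite-time singularities of the Bach flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bach flow on a closed four-manifold can become singular in finite time. The initial metrics live on $\mathbb{CP}^2$, have positive scalar curvature, and have Weyl energy as close as we wish to its absolute minimum. At the singular time a projective line shrinks to a point, the curvature blows up at a Type II rate, and the rescaled metrics converge to the Burns metric. The conformal classes degenerate as well. The proof rests on a quantity which is almost conserved for as long as the solution is smooth, and whose conservation is incompatible with the decay of the energy.

## 1. Introduction

To find canonical metrics with a gradient flow, one must know whether and how the flow breaks down. When the energy is scale invariant, the answer depends on fine features of the equation. The harmonic map heat flow of surfaces can blow up in finite time [CDY], while the Yang–Mills flow in dimension four cannot [Wa]. This paper treats the corresponding question for the Weyl energy
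$$\mathcal W(g)=\int_M|W|^2\,dV$$
of a closed four-manifold.

The gradient of $\mathcal W$ is $-4\,\mathrm{Ba}$, where $\mathrm{Ba}$ is the Bach tensor. Since $\mathcal W$ is conformally invariant, its gradient flow is degenerate in the conformal direction. Bahuaud and Helliwell [BH1, BH2] showed that the *Bach flow*
$$\partial_tg=\mathrm{Ba}+\tfrac1{12}(\Delta S)\,g,\qquad g(0)=g_0, \tag{1.1}$$
where $S$ is the scalar curvature, has a unique short-time solution. This flow preserves volume and decreases $\mathcal W$.

Lopez [Lo] proved that a solution of (1.1) continues as long as its curvature is bounded, and described blow-up limits under a Sobolev bound. Homogeneous solutions are analyzed in [He, Th]. Bahuaud, Guenther, Isenberg and Mazzeo [BGIM] proved linear stability at metrics of constant curvature, and nonlinear stability at hyperbolic space and nearby Poincaré–Einstein metrics. To our knowledge, it has remained open whether a solution on a closed four-manifold ever becomes singular in finite time. We show that this happens, even at energies arbitrarily close to the minimum.

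On $M=\mathbb{CP}^2$ the signature formula gives $\mathcal W\ge48\pi^2$, with equality for the Fubini–Study metric. Fix a point $o$, and let $\Sigma$ be the projective line at maximal distance from it. We call a metric *invariant* if it is preserved by the group $U(2)\rtimes\mathbb Z_2$ of Fubini–Study isometries fixing $o$.

**Theorem 1.1 (Finite-Time Singularities of the Bach Flow).** *For every $\varepsilon>0$ there is a nonempty $C^\infty$-open subset $\mathcal U_\varepsilon$ of the space of invariant unit-volume metrics on $\mathbb{CP}^2$ with the following property. Every $g_0\in\mathcal U_\varepsilon$ has positive scalar curvature and satisfies $\mathcal W(g_0)<48\pi^2+\varepsilon$, and the maximal smooth solution of (1.1) exists on an interval $[0,T)$ with $T<\varepsilon$.*

We also identify the singularity. The Burns metric is the complete, scalar-flat, asymptotically Euclidean Kähler metric on the blow-up of $\mathbb C^2$ at the origin. We scale it so that the exceptional curve has area $\pi$.

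**Theorem 1.2 (Structure of the Singularity).** *Let $g_0\in\mathcal U_\varepsilon$, and let $\pi A(t)$ be the area of $\Sigma$ with respect to $g(t)$. As $t\to T$ the following hold.*

1. *$A(t)=o\big((T-t)^{1/2}\big)$, and $A(t)\max_M|\mathrm{Rm}|$ stays between two positive constants. Hence $(T-t)^{1/2}\max_M|\mathrm{Rm}|\to\infty$, so the singularity is of Type II.*
2. *For $p\in\Sigma$, the spaces $(M,A(t)^{-1}g(t),p)$ converge to the Burns metric in the smooth pointed Cheeger–Gromov sense.*
3. *The conformal classes degenerate: there is no sequence $t_i\to T$ for which conformal multiples of $g(t_i)$, pulled back by diffeomorphisms, converge in $C^2$ to a metric on $M$.*

Here is the mechanism. Our metrics resemble a round $S^4$ with a small Burns bubble attached at one pole. On the sphere, the tail of the bubble is a stationary solution $h$ of the linearized flow, which is singular at the pole. The $L^2$ norm of $h$ diverges only logarithmically, so one can pair $h$ with the deviation of the conformal class from the round one. We show that a corrected version $Q$ of this pairing is almost conserved. With our sign for $h$, a bubble of any positive size contributes negatively to $Q$. The remaining contribution is controlled by $\mathcal W-48\pi^2$, which decays exponentially. So if $Q$ is initially positive and not too small, the solution cannot stay smooth.

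Two points need care. The flow (1.1) is not a gradient flow, and $\mathcal W$ gives no information on the conformal factor, so a second energy is required. Also, every estimate must be uniform in the size of the bubble, with no logarithmic loss.

A logarithmically divergent zero mode also drives blow-up for the corotational harmonic map flow [BHK, RS], and that picture guided us. The coordinates below, in which the Weyl tensor is linear, come from the theory of conformally Kähler metrics; see Derdziński [De] and Naff–Weber [NW], who also compute the Bach tensor in them.

Among other fourth-order flows, finite-time singularities have been found for biharmonic maps [LY], for the $L^2$ curvature flow in dimensions at least five [St], and for the Calabi flow on $\mathbb{CP}^{10}$ [O]. Bour [Bo] excluded them for certain four-dimensional gradient flows with small initial energy. The Ricci flow can also contract a projective line, but there the rate is Type I [Ma, KO]. We make no claim about the other conformal normalizations studied in [CLQ, CKY], or about perturbations which break the symmetry.

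In §2 we reduce (1.1) to one space variable. Section 3 contains estimates for a single metric, and §4 the two energy inequalities. In §5 we construct $Q$ and prove Theorem 1.1. Theorem 1.2 is proved in §6. Appendix A solves an auxiliary ordinary differential equation, and Appendix B records the curvature formulæ.

## 2. Background

### 2.1. Conventions

As in [BGIM], $|W|$ is the norm of a $(0,4)$ tensor and $\Delta=\operatorname{tr}\nabla^2$. Let $\eta_1,\eta_2,\eta_3$ be the standard orthonormal coframe of the unit $S^3$, with $\eta_1$ dual to the Hopf field. On $M\setminus(\Sigma\cup\{o\})$ an invariant metric has the form
$$dr^2+f_1^2\eta_1^2+f_2^2(\eta_2^2+\eta_3^2),$$
where $r$ is the distance to $\Sigma$. Put $C=f_2^2$, $F=f_1^2/f_2^2$ and $z=\int_0^r2f_1f_2^{-2}\,dr$. Then
$$g=C\Big(\frac{dz^2}{4F}+F\eta_1^2+\eta_2^2+\eta_3^2\Big),\qquad 0<z<\infty. \tag{2.1}$$
A prime denotes $\partial_z$. A pair of positive functions $C,F$ defines a smooth metric on $M$ exactly when:

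- $C$ and $F$ are smooth on $[0,\infty)$, with $C(0)>0$, $F(0)=0$ and $F'(0)=1$;
- near $z=\infty$, the functions $e^zC$ and $F$ are smooth positive functions of $e^{-z}$, with $F(\infty)=1$.

Unless otherwise indicated, integrals are over $(0,\infty)$ with respect to $dz$, and $\|\cdot\|$ is the corresponding $L^2$ norm. For invariant functions,
$$\int_Mf\,dV=\pi^2\int fC^2,\qquad \Delta f=4C^{-2}(CFf')'.$$
The area of $\Sigma$ is $\pi A$, where $A=C(0)$.

Let $F_0=1-e^{-z}$. The choice $F=F_0$ gives the Fubini–Study metric if $C=e^{-z}$, and the Burns metric if $C=e^z$. We define
$$\begin{gathered}
k=F-F_0,\qquad n=k'+k=F'+F-1,\\
P=F''+3F'+2(F-1)=k''+3k'+2k=n'+2n,\\
R=P'-P,\qquad U=P'-2P,\qquad B=R'-2R=U'-U,\\
\beta=\tfrac12(1-C'/C),\qquad X=F\beta .
\end{gathered}$$
By Appendix B,
$$CS=24\big(X'+X(1-\beta)\big)-4P,\qquad C^2|W|^2=\tfrac83\big(P^2+(P-6F')^2\big). \tag{2.2}$$
Since $(P-6F')^2-P^2=-6\big(F'^2+2(F-1)^2\big)'$ has integral $18$, we obtain
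$$\mathcal W=48\pi^2+\tfrac{16}3\pi^2\|P\|^2. \tag{2.3}$$

### 2.2. Variational formulæ

For a smooth family of invariant metrics, a dot denotes the time derivative at a fixed point of $M$. The coordinate $z$ depends on time. Set
$$V=\dot z,\qquad\psi=V',\qquad\varphi=\dot F/F,\qquad\theta=\varphi-\psi,\qquad\gamma=\dot C/C .$$
Then $V(0)=0$, $(dz)^{\displaystyle\cdot}=\psi\,dz$ and $(f')^{\displaystyle\cdot}=(\dot f)'-\psi f'$.

The eigenvalues of $\dot g$ are $\gamma+\psi-\theta$, $\gamma+\psi+\theta$, $\gamma$, $\gamma$. Its trace is $4\gamma+2\psi$, and its trace-free part has squared norm $\psi^2+2\theta^2$. We also have
$$\dot\beta=-\tfrac12\gamma'+(\tfrac12-\beta)\psi,\qquad \dot X=\theta X+\tfrac12F\psi-\tfrac12F\gamma', \tag{2.4}$$
and
$$\dot P=(\partial_z^2+3\partial_z+2)(F\varphi)-(2F''+3F')\psi-F'\psi'.$$
If $\dot g$ is supported away from $\Sigma$ and $o$, integration by parts gives
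$$\frac d{dt}\,\tfrac12\|P\|^2=\int(FB\varphi+H\psi),\qquad H:=UF'+2nP-\tfrac12P^2. \tag{2.5}$$

### 2.3. The Bach flow

By uniqueness, (1.1) preserves invariance. Compare (2.3) and (2.5) with $\nabla\mathcal W=-4\,\mathrm{Ba}$, and recall that $\mathrm{Ba}$ is trace-free. We find that (1.1) reads
$$C^2\psi=-\tfrac83(H+FB),\qquad C^2\theta=-\tfrac43FB,\qquad\gamma=-\tfrac12\psi+\tfrac1{12}\Delta S. \tag{2.6}$$
From now on $\psi,\theta,\gamma$ are given by (2.6). The identity $\frac d{dt}\mathcal W=-4\int_M|\mathrm{Ba}|^2dV$ becomes
$$\frac d{dt}\|P\|^2=-\tfrac34D_1,\qquad D_1:=\|C\psi\|^2+2\|C\theta\|^2. \tag{2.7}$$

In §6 we use two results of Lopez [Lo, Theorems 1.1 and 1.2] on solutions of (1.1) on closed four-manifolds.

**(L1)** If $K\ge1$ and $|\mathrm{Rm}|\le K$ on $[t_0,t]$, then $|\nabla^j\mathrm{Rm}|\le c_j\big(K+(t-t_0)^{-1/2}\big)^{1+j/2}$ at time $t$, where $c_j$ depends only on $j$.

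**(L2)** If the maximal existence time $T$ is finite, then $\limsup_{t\to T}\max_M|\mathrm{Rm}|=\infty$.

## 3. Metrics with a small bubble

We normalize the volume by $\int C^2=\frac16$. Let $z=L$ be the orbit which bisects the volume, and put
$$x=z-L,\qquad a=e^{-L},\qquad\sigma=\frac{e^x}{1+e^x},\qquad C_*=\sigma'=\sigma(1-\sigma).$$
The pair $F=1$, $C=C_*$, with $x\in\mathbb R$, describes the round sphere of radius $\frac12$. For it $X=\beta=\sigma$. We therefore measure the conformal factor by
$$q=X'-X(1-X).$$

**Definition.** An invariant metric with $\int C^2=\frac16$ is *$\delta$-admissible* if
$$\|P\|\le\delta,\qquad\|q\|\le\delta^{1/3},\qquad a\le\delta.$$

No lower bound on $a$ is imposed. In this section the metric is $\delta$-admissible and $\delta$ is smaller than an absolute constant. The symbols $\lesssim$, $\asymp$ and $O(\cdot)$ involve absolute constants only.

We use the following form of Young's inequality repeatedly. If $|f(z)|\lesssim\int e^{-c|z-y|}|u(y)|\,dy$ for a fixed $c>0$, then $\|f\|_{L^p}+\|f\|_\infty\lesssim\|u\|_{L^p}$ for $p=1,2$.

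### 3.1. Consequences of admissibility

**Lemma 3.1.** *We have*
$$|k|/F+|k'|\lesssim\int_0^ze^{y-z}|P(y)|\,dy. \tag{3.1}$$
*In particular $\|k\|_{H^2}+\|k/F\|+\|k/F\|_\infty+\|k'\|_\infty\lesssim\delta$. Moreover,*
$$|X|\lesssim\sigma+\delta^{1/3},\qquad\|X\|_{H^1(0,1)}\lesssim\delta^{1/3},\qquad\|\beta-\sigma\|\lesssim\delta^{1/4}. \tag{3.2}$$
*Finally, with $\nu=1/100$,*
$$C_*^{1+\nu}\lesssim C\lesssim C_*^{1-\nu}, \tag{3.3}$$
$$C(y)/C(z)\lesssim e^{(1+\nu)|y-z|}\quad\text{for all }y,z, \tag{3.4}$$
$$C(y)/C(z)\lesssim e^{-|y-z|/2}\quad\text{if }y\le z\le L+1\text{ or }L-1\le z\le y. \tag{3.5}$$

*Proof.* Since $k(0)=k'(0)=0$,
$$k(z)=\int_0^ze^{y-z}F_0(z-y)P(y)\,dy .$$
As $F_0(z-y)\le F_0(z)$, this gives (3.1) with $F_0$ in place of $F$. Hence $F/F_0=1+O(\delta)$, and (3.1) follows.

We have $X(0)=0$ and $X(\infty)=1$. Choose $z_1$ with $X(z_1)=\frac12$, let $\sigma_1=(1+e^{z_1-z})^{-1}$, and set $v=X-\sigma_1$. Then $v(z_1)=0$ and
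$$v'=-\big(\tanh\tfrac{z-z_1}2+v\big)v+q .$$
Integrate away from $z_1$ in either direction. As long as $|v|\le\frac14$, we obtain $|v(z)|\le4\int e^{-3|z-y|/4}|q(y)|\,dy$. By continuity this holds everywhere, and so $\|v\|_{H^1}\lesssim\delta^{1/3}$. Evaluating at $z=0$ gives $e^{-z_1}\lesssim\delta^{1/3}$, and hence $\|X\|_{H^1(0,1)}\lesssim\delta^{1/3}$.

Next, $\beta-X=X(e^{-z}-k)/F$. Using Hardy's inequality on $(0,1)$, we find
$$\|\beta-\sigma_1\|\lesssim\delta^{1/3}+\|\sigma_1e^{-z}\|\lesssim\delta^{1/3}+e^{-z_1}(1+z_1)^{1/2}\lesssim\delta^{1/4}.$$
Since $\big(\log(C/\sigma_1')\big)'=2(\sigma_1-\beta)$, there is a constant $c_0$ with
$$C=c_0\,\sigma_1'\exp O\big(\delta^{1/4}|z-z_1|^{1/2}\big).$$
The integral of $C^2$ on each side of $z_1$ is therefore $c_0^2\big(\frac1{12}+O(\delta^{1/4})\big)$. It follows that $c_0=1+O(\delta^{1/4})$ and $L=z_1+O(\delta^{1/4})$. This proves (3.2).

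Finally, $\log(C/C_*)$ is $O(\delta^{1/4})$ at $z=L$, and it changes by $O(\delta^{1/4}|y-z|^{1/2})$ between $y$ and $z$. Since $C_*\asymp e^{-|x|}$, we obtain (3.3)–(3.5). ∎

### 3.2. The Bach dissipation

We use the weighted norm
$$\|f\|_\sharp=\|C^{-1/2}f\|+\|C^{-1/2}f\|_\infty ,$$
which satisfies $\|fu/C\|\le\|f\|_\sharp\|u\|_\sharp$.

**Lemma 3.2.** *We have*
$$\|R/C\|+\|FR'/C\|+\|C^{-9/10}U\|+\|C^{-9/10}P\|+\|P/C\|_{L^2(x\ge-1)}\lesssim D_1^{1/2}, \tag{3.6}$$
$$\|P\|_\sharp^2+\|k/F\|_\sharp^2+\|k'\|_\sharp^2+\|k''\|_\sharp^2\lesssim\delta D_1^{1/2}. \tag{3.7}$$

*Proof.* By (2.6), $\|FB/C\|+\|H/C\|\lesssim D_1^{1/2}$. Since $P$ and its derivatives decay at infinity,
$$R(z)=-\int_z^\infty e^{2(z-y)}B\,dy,\quad U(z)=-\int_z^\infty e^{z-y}B\,dy,\quad P(z)=-\int_z^\infty e^{z-y}R\,dy .$$
On $[\frac12,\infty)$ we have $F\asymp1$. There the first two formulæ, (3.4) and $C\lesssim1$ give the bounds for $R/C$ and $C^{-9/10}U$.

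On $[0,1]$ we have $C\asymp A$ and $F'\asymp1$. The definition of $H$ gives
$$\|U\|_{L^2(0,1)}\lesssim AD_1^{1/2}+\delta\|P\|_{H^1(0,1)}.$$
Since $P'=2P+U$ and $P=R-U$,
$$\|P\|_{H^1(0,1)}\lesssim\|P\|_{L^2(1/2,1)}+\|U\|_{L^2(0,1)}\lesssim AD_1^{1/2}+\delta\|P\|_{H^1(0,1)}.$$
Absorbing the last term extends the bounds for $R$ and $U$ to $[0,1]$. The rest of (3.6) follows from $FR'=FB+2FR$, from $P=R-U$, and from the third formula together with (3.5).

For (3.7), integrate $(e^{-2z}P^2)'=2e^{-2z}PR$ to get
$$\frac{P^2}C(z)\le2\int_z^\infty e^{2(z-y)}\,\frac{C(y)}{C(z)}\,\Big|\frac{PR}C\Big|(y)\,dy .$$
By (3.4), $\|P\|_\sharp^2\lesssim\|P\|\,\|R/C\|\lesssim\delta D_1^{1/2}$. The other terms are bounded using (3.1), (3.4) and $k''=P-3k'-2k$. ∎

### 3.3. The conformal dissipation

Fix a smooth function $\zeta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Unless an argument is displayed, $\zeta=\zeta(x)$. Define
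$$Y=F(\beta-\zeta),\qquad N=X'+X(1-\beta)-\zeta F',\qquad s=N/C,\qquad\widetilde P=P-6\zeta F'.$$
By (2.2), $24s=S+4\widetilde P/C$. Thus $24s$ is the scalar curvature corrected by components of the Weyl tensor. It is a smooth function on $M$. Our second energy will be $\|N\|^2$. Put
$$J=CFs',\qquad I=CF(\widetilde P/C)',\qquad D_2=\|J'/C\|^2,\qquad D=D_1+D_2 .$$
Then
$$\tfrac1{12}C^2\Delta S=8J'-\tfrac43I'. \tag{3.8}$$

**Lemma 3.3.** $\|N\|^2=\frac23+\|q\|^2+O(\delta)$.

*Proof.* Let $N_0=X'+X(1-X)=q+2X(1-X)$. Then
$$\|N_0\|^2=\|q\|^2+4\int X(1-X)X'=\|q\|^2+\tfrac23 .$$
With $E=X^2e^{-z}/F$, we have $N=N_0-E+(X^2k/F-\zeta F')$. The term in parentheses has norm $O(\delta+a)=O(\delta)$. By (3.2), and Hardy's inequality on $(0,1)$,
$$\|E\|\lesssim\delta^{2/3}+a,\qquad\int|X|E\lesssim\delta+a .$$
Hence $\|E\|^2+\int|N_0|E\lesssim\delta$. ∎

**Lemma 3.4.** *We have*
$$\|s'\|\lesssim D_2^{1/2},\qquad\|N\|_\sharp^2+\|Y/F\|_\sharp^2+\|Y'\|_\sharp^2\lesssim1+D_2^{1/2}, \tag{3.9}$$
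$$\|I'/C\|\lesssim D_1^{1/2}+\delta\big(1+D_2^{1/2}\big). \tag{3.10}$$

*Proof.* The function $J$ vanishes at $0$ and at $\infty$. Integrate $J'$ from $0$ when $z\le L$, and from $\infty$ when $z\ge L$. Then (3.5), and Hardy's inequality on $(0,1)$, give $\|s'\|=\|J/(CF)\|\lesssim D_2^{1/2}$.

Next, integrate $(s^2)'$ between $L$ and $z$. By (3.5),
$$\frac{N^2}C(z)=Cs^2(z)\lesssim C(z)s(L)^2+\int e^{-|z-y|/2}|Ns'|(y)\,dy .$$
Also $s(L)^2\lesssim\|N\|^2+\|N\|\|s'\|$, since $C\asymp1$ on $[L,L+1]$. Lemma 3.3 gives $\|N\|\lesssim1$, and the bound for $\|N\|_\sharp$ follows.

For $x\le-1$ we have $Y'+(1-\beta)Y=N$ and $Y(0)=0$. For $x\ge1$ we have $Y'-\beta Y=N$ and $Y(\infty)=0$. The integrating factors are $(Ce^{z})^{1/2}$ and $(Ce^{-z})^{1/2}$. In both cases
$$\frac{|Y|}{C^{1/2}}(z)\le\int\frac{C(y)}{C(z)}\,e^{-|z-y|/2}\,\frac{|N|}{C^{1/2}}(y)\,dy,$$
where the integral is over $(0,z)$ or $(z,\infty)$ respectively. Here $C(y)/C(z)\lesssim1$ by (3.5). Since $F\asymp\min(z,1)$ and $Y$ is bounded, we get $\|Y/F\|_\sharp\lesssim1+\|N\|_\sharp$. The identity $Y'=N-F\zeta'-F\beta(1-\beta)$ gives
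$$|Y'|\lesssim|N|+|Y|/F+\mathbf 1_{|x|\le1}.$$
This completes (3.9).

For (3.10), write $I=F\widetilde R+2Y\widetilde P$, where
$$\widetilde R:=\widetilde P'-(1-2\zeta)\widetilde P=R+\zeta(12n-4P)+\big(12\zeta(1-\zeta)-6\zeta'\big)F'.$$
Solving $n'+2n=P$ forward from $x=-1$, and using (3.4) and (3.6), we find $\|n/C\|_{L^2(x\ge-1)}\lesssim\delta+D_1^{1/2}$. Since $P'=P+R$ and $\|F'\|_{H^1(|x|\le1)}\lesssim\delta$, it follows from (3.6) that
$$\|\widetilde R/C\|+\|(F\widetilde R)'/C\|\lesssim\delta+D_1^{1/2}.$$
Finally, $(Y\widetilde P)'=Y\widetilde R+\big(Y'+(1-2\zeta)Y\big)\widetilde P$. By (3.7), $\|\widetilde P\|_\sharp\lesssim\delta^{1/2}D_1^{1/4}+a$. Hence
$$\big(\|Y'\|_\sharp+\|Y\|_\sharp\big)\|\widetilde P\|_\sharp\lesssim\big(1+D_2^{1/4}\big)\big(\delta^{1/2}D_1^{1/4}+\delta\big)\lesssim D_1^{1/2}+\delta\big(1+D_2^{1/2}\big).$$
This proves (3.10). ∎

## 4. Energy inequalities

In this section $g(t)$ is a solution of (1.1) which is $\delta$-admissible at the times considered. By (3.6), $\|P\|^2\lesssim D_1$. So (2.7) gives our first inequality.

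**Proposition 4.1.** *There is an absolute constant $\lambda>0$ such that $\frac d{dt}\|P\|^2\le-2\lambda\|P\|^2$.*

Write $dL/dt=V(L)+\ell$. The volume form evolves by the factor $\frac16\Delta S$, so the definition of $L$ gives
$$C(L)^2\,\ell=-\tfrac16\int_0^LC^2\Delta S\,dz.$$
By (2.6), (3.8) and (3.10),
$$|\ell|+\|C\gamma\|\lesssim\delta+D^{1/2}. \tag{4.1}$$
Integrating $V'=\psi$ from $L$ and using (3.5), we also have
$$\|C(V-V(L))\|+\|C(V-V(L))\|_\infty\lesssim D_1^{1/2}. \tag{4.2}$$

**Proposition 4.2.** *There is an absolute constant $c$ such that*
$$\frac d{dt}\,\tfrac12\|N\|^2\le-2D_2+c\big(D_1+D_1^{1/2}+\delta^2\big).$$

*Proof.* Let $Z=\theta X+\frac12F\psi$. By (2.4),
$$\dot N=-\frac{(CF\gamma')'}{2C}+Z'+(1-\beta)Z-\big(N-\tfrac12X\big)\psi-\zeta(F\varphi)'-\dot\zeta F',$$
where $\dot\zeta=(V-V(L)-\ell)\zeta'$. Insert this in $\frac d{dt}\frac12\|N\|^2=\int\big(N\dot N+\frac12\psi N^2\big)$, integrate by parts, and use $N'=(1-2\beta)N+Cs'$. There are no boundary terms, because $F$ vanishes at $0$, while $C$ and $N$ vanish at $\infty$. We obtain
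$$\begin{aligned}
\frac d{dt}\,\tfrac12\|N\|^2={}&-\tfrac12\int\gamma J'-\int Cs'\big(Y\theta+(\tfrac12-\zeta)F\psi\big)\\
&+\int N\theta\Big(\frac{Y^2}F+F\big(\zeta'+\zeta(1-\zeta)\big)\Big)\\
&+\int N\psi\Big((1-2\zeta)Y-\tfrac12N+F\big(\zeta'+2\zeta(1-\zeta)\big)\Big)-\int\dot\zeta F'N .
\end{aligned}$$
By (2.6), (3.8) and (3.10), the first term equals
$$-4D_2+\int J'\Big(\frac\psi4+\frac{2I'}{3C^2}\Big)=-4D_2+O\Big(D_2^{1/2}\big(D_1^{1/2}+\delta+\delta D_2^{1/2}\big)\Big).$$
By (3.9) and the boundedness of $Y$, the next three terms are $O\big(D_1^{1/2}(1+D_2^{1/2})\big)$. By (4.1) and (4.2), the last term is $O\big(\delta(\delta+D^{1/2})\big)$. For small $\delta$, the result follows from the arithmetic–geometric mean inequality. ∎

## 5. Blow-up in finite time

### 5.1. An almost conserved quantity

At the round sphere, the linearization of (2.6) for $f=F-1$ is
$$\partial_tf=-4C_*^{-2}(\partial_x^2-1)(\partial_x^2-4)f.$$
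The function $e^{-x}$ is a stationary solution, and the tail of the bubble is $F_0-1=-ae^{-x}$. This suggests pairing $F-1$ with
$$e^{-x}C_*^2=e^x\chi,\qquad\text{where }\chi=(1-\sigma)^4 .$$

This weight must be corrected near $\Sigma$. Appendix A provides a smooth function $\Omega(z)$ on $[0,\infty)$ with
$$(F_0^2\Omega')'=\tfrac23e^{-z}F_0\Omega,\quad\Omega(0)>0,\quad\Omega'\asymp1,\quad|\Omega'-1|+|\Omega''|\lesssim(1+z)e^{-z}. \tag{5.1}$$
Define the following functions of $z$ and $L$:
$$w=\Omega'+(1-\Omega')\,\zeta(z-L/2),\qquad\varpi=e^x\chi w,\qquad m(L)=\Omega(0)+\int\chi w .$$
Then $w\asymp1$ and $m(L)\asymp L$. We set
$$Q=\int k\varpi-\Phi(L),\qquad\Phi(L)=\int_L^\infty e^{-l}m(l)\,dl\asymp aL. \tag{5.2}$$

**Proposition 5.1.** *Along a $\delta$-admissible solution of (1.1),*
$$\Big|\frac{dQ}{dt}\Big|\lesssim\delta^{3/16}D_1^{1/2}(1+D)^{1/2}+\delta|\log\delta|\big(\delta+D^{1/2}\big).$$

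*Proof.* Let
$$u=|P|+|k|/F+|k'|+(1-\sigma)^2|\beta-\sigma|,\qquad\Theta=\|C^{-1/8}u\|+a^{1/3}.$$
By Lemma 3.1, $\|u\|\lesssim\delta^{1/4}$. By (3.3), (3.7) and (3.9), $\|C^{-1/2}u\|\lesssim(1+D)^{1/4}$. Here we use that $\beta=Y/F$ for $x\le-1$, and that $(1-\sigma)^2C^{-1/2}$ is bounded for $x\ge-1$. Hölder's inequality gives
$$\Theta\le\|u\|^{3/4}\|C^{-1/2}u\|^{1/4}+a^{1/3}\lesssim\delta^{3/16}(1+D)^{1/2}.$$
In view of (4.1), it suffices to prove
$$|dQ/dt|\lesssim\Theta D_1^{1/2}+\delta|\log\delta|\,|\ell|. \tag{5.3}$$

*Step 1: differentiating $Q$.* At fixed $z$, the time derivative of $k$ is $F\varphi-VF'$. Write $F=F_0+k$, note that $F_0'\varpi=a\chi w$, and integrate the term $Vk'\varpi$ by parts. Since $V(z)=\int_0^z\psi$, Fubini's theorem gives $mV(L)-\int V\chi w=\int\psi\widetilde\Omega$, where
$$\widetilde\Omega(z)=\Omega(0)+\int_0^z\chi w\quad(z<L),\qquad\widetilde\Omega(z)=-\int_z^\infty\chi w\quad(z>L).$$
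The result is
$$\begin{aligned}
\frac{dQ}{dt}={}&\int\big(F_0\varpi\varphi+a\widetilde\Omega\psi\big)+\ell\Big(am+\int k\,\partial_L\varpi\Big)\\
&+\int k\big((\varphi+\psi)\varpi+(V-V(L))\varpi'\big)+V(L)\int k\,(\partial_z+\partial_L)\varpi .
\end{aligned} \tag{5.4}$$

*Step 2: the last three terms of (5.4).* We have $|\varpi|+|\varpi'|+|\partial_L\varpi|\lesssim C_*\lesssim C^{1-2\nu}$. The second term is thus $O\big((aL+\delta)|\ell|\big)$, and $aL\le\delta|\log\delta|$. By (4.2), the third term is $O\big(\|C^{-2\nu}k\|D_1^{1/2}\big)=O(\Theta D_1^{1/2})$.

For the fourth term, evaluating (4.2) at $z=0$ and using (3.3) gives $|V(L)|\lesssim a^{-1-\nu}D_1^{1/2}$. The function $(\partial_z+\partial_L)\varpi=e^x\chi\,(\partial_z+\partial_L)w$ is $O(aL)$, and it vanishes for $z>L/2+1$. So the fourth term is at most a constant times
$$a^{-\nu}L\,\|C^{1/8}\|_{L^2(0,L/2+1)}\,\Theta D_1^{1/2}\lesssim L\,a^{(1-\nu)/16-\nu}\,\Theta D_1^{1/2}\lesssim\Theta D_1^{1/2}.$$

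*Step 3: simplifying the first term.* We claim that
$$|\varpi-e^x\chi\Omega'|+a|\widetilde\Omega-\chi\Omega|\lesssim a^{2/5}(1-\sigma)C_* . \tag{5.5}$$
The function $w-\Omega'$ vanishes for $z<L/2-1$ and is $O((1+z)e^{-z})$. This bounds the first summand. For $x<0$, the function $\widetilde\Omega-\chi\Omega$ is $O(a)$ at $z=0$ and has derivative $\chi(w-\Omega')-\chi'\Omega=O(Le^x)$. Hence it is $O(Le^x)$. For $x>0$, both $\widetilde\Omega$ and $\chi\Omega$ are $O((1+z)e^{-4x})$. This proves (5.5).

By (3.3), $\|(1-\sigma)C_*/C\|\lesssim a^{-\nu}$. So, up to an error $O(a^{1/3}D_1^{1/2})$, the first term of (5.4) equals
$$\mathcal T=\int e^x\chi\big(F_0\Omega'\varphi+e^{-z}\Omega\psi\big).$$

*Step 4: the cancellation.* Let
$$\xi=4F_0^2\Omega'+\tfrac83e^{-z}F_0\Omega,\qquad\mu=C_*^2/C^2.$$
The differential equation in (5.1) says precisely that
$$e^z\xi'=\tfrac83\big(F_0\Omega'+e^{-z}\Omega\big).$$
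In particular $|\xi|\lesssim F_0$ and $|e^z\xi'|\lesssim1$. By (2.6), $C^2\varphi=-4FB-\frac83H$ and $C^2\psi=-\frac83(FB+H)$. Therefore
$$\mathcal T=-\int\mu e^{-x}\Big(\xi\,\frac F{F_0}\,B+e^z\xi'H\Big).$$
Now use $B=U'-U$ and $H=e^{-z}U+k'U+2nP-\frac12P^2$. The linear terms combine to a derivative:
$$e^{-x}(\xi B+\xi'U)=(e^{-x}\xi U)'.$$
We have $\xi(0)=0$ and $\mu'=4(\beta-\sigma)\mu$, and $\mu$ has a finite limit at infinity. Integrating by parts,
$$\mathcal T=\int\mu e^{-x}\Big(4(\beta-\sigma)\xi U-\frac\xi{F_0}\,\frac kF\,FB-e^z\xi'\big(k'U+2nP-\tfrac12P^2\big)\Big).$$
Every term is now quadratic. Moreover $\mu e^{-x}=(1-\sigma)^2C_*/C^2\lesssim(1-\sigma)^2C^{-1-2\nu}$, and $1+2\nu<\frac9{10}+\frac18$. By (3.6),
$$|\mathcal T|\lesssim\int C^{-1-2\nu}u\,\big(|U|+|P|+|FB|\big)\lesssim\Theta D_1^{1/2}.$$
This proves (5.3). ∎

### 5.2. A criterion for blow-up

On $H^2(\mathbb R)$ the norm $\|f''+3f'+2f\|_{L^2(\mathbb R)}$ is equivalent to the usual one. Hence
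$$\kappa=\sup\Big\{\int_{\mathbb R}fe^x\chi\,dx\ :\ f\in C_c^\infty(\mathbb R),\ \|f''+3f'+2f\|_{L^2(\mathbb R)}<1\Big\}$$
is finite and positive. The extension of $k$ by zero lies in $H^2(\mathbb R)$, and $\|\varpi-e^x\chi\|\lesssim aL^{3/2}$. So for a $\delta$-admissible metric,
$$Q+\Phi(L)=\int k\varpi\le\big(\kappa+O(\delta^{1/2})\big)\|P\|. \tag{5.6}$$

**Theorem 5.2.** *Let $\tau>0$ and $\rho>\kappa e^{-\lambda\tau}$. There is $\delta_0>0$ such that the following holds for $0<\delta<\delta_0$. Let $g_0$ be an invariant metric with $\int C^2=\frac16$ and*
$$\|P\|<\delta,\qquad\|q\|^2<\delta,\qquad a<\delta,\qquad Q>\rho\delta. \tag{5.7}$$
*Then the maximal existence time of (1.1) satisfies $T\le\tau$. Moreover, $g(t)$ is $\delta$-admissible and $Q\ge\rho\delta/2$ for all $t<T$, and $\int_0^TD\,dt<\infty$.*

*Proof.* In this proof constants may depend on $\tau$ and $\rho$. Suppose that $g(t)$ is $\delta$-admissible on $[0,t_1]$, where $t_1<T$ and $t_1\le\tau$. By (2.7) and Proposition 4.1,
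$$\int_0^{t_1}D_1\,dt\le\tfrac43\delta^2,\qquad\|P(t_1)\|<\delta e^{-\lambda t_1}.$$
Integrating Proposition 4.2, and applying Lemma 3.3 at both endpoints, gives
$$\|q(t_1)\|^2+\int_0^{t_1}D_2\,dt\lesssim\delta. \tag{5.8}$$
Proposition 5.1 and the Cauchy–Schwarz inequality now give
$$|Q(t_1)-Q(0)|\lesssim\delta^{19/16}+\delta^{3/2}|\log\delta|\lesssim\delta^{9/8}. \tag{5.9}$$
Thus $Q(t_1)\ge\rho\delta/2$ for small $\delta$. By (5.2) and (5.6), $aL\lesssim\delta$ at time $t_1$. Since $L\ge|\log\delta|$, this implies $a\le\delta/2$. By (5.8), $\|q(t_1)\|\le\frac12\delta^{1/3}$.

All three admissibility inequalities are therefore strict at $t_1$. The volume is preserved, so by continuity $g(t)$ is $\delta$-admissible throughout $[0,T)\cap[0,\tau]$, and the estimates above hold there.

If $T>\tau$, then (5.9), (5.6) and $\Phi>0$ give
$$\rho\delta-O(\delta^{9/8})\le Q(\tau)\le\big(\kappa+O(\delta^{1/2})\big)\delta e^{-\lambda\tau}.$$
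This is impossible for small $\delta$. ∎

### 5.3. Proof of Theorem 1.1

Let $\tau=\varepsilon/2$ and choose $\rho\in(\kappa e^{-\lambda\tau},\kappa)$. Fix $f\in C_c^\infty(\mathbb R)$ with
$$\|f''+3f'+2f\|_{L^2(\mathbb R)}<1,\qquad\int_{\mathbb R}fe^x\chi\,dx>\rho.$$
For small $\delta$ and large $L_0$, put
$$\sigma_0=(1+e^{L_0-z})^{-1},\qquad F=F_0+\delta f(z-L_0),\qquad C=c_0\,\sigma_0(1-\sigma_0),$$
where $c_0$ is chosen so that $\int C^2=\frac16$. This pair defines a smooth invariant metric on $\mathbb{CP}^2$. It has $\|P\|<\delta$, $\beta=\sigma_0$, and
$$q=F'\sigma_0+F(F-1)\sigma_0^2.$$

Let $L_0\to\infty$ with $\delta$ fixed. Then $c_0\to1$, $L-L_0\to0$, $a\to0$ and $Q\to\delta\int_{\mathbb R}fe^x\chi\,dx$. Also $\limsup\|q\|\le c_f\delta$, where $c_f$ depends only on $f$. So (5.7) holds if $\delta$ is small and $L_0$ is then taken large.

By (2.2),
$$c_0S=\frac{24F'}{1-\sigma_0}+48F-\frac{4P}{\sigma_0(1-\sigma_0)} .$$
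For $F=F_0$ the right side is at least $24e^{-z}+48(1-e^{-z})\ge24$. The perturbation changes it by at most $\delta$ times a constant depending only on $f$. Hence $S>0$ for small $\delta$. By (2.3), $\mathcal W<48\pi^2+\frac{16}3\pi^2\delta^2<48\pi^2+\varepsilon$ for small $\delta$.

The conditions (5.7) and $S>0$ are open among invariant metrics of volume $\pi^2/6$. Let $\mathcal U_\varepsilon$ consist of the metrics satisfying them, rescaled to unit volume. Rescaling multiplies the existence time by $6/\pi^2<1$, so Theorem 5.2 gives $T<\varepsilon$. ∎

## 6. The structure of the singularity

We return to the normalization $\int C^2=\frac16$. We need one more estimate for a single metric.

**Lemma 6.1.** *A $\delta$-admissible metric satisfies*
$$\int_M|\mathrm{Rm}|^4\,dV\lesssim A^{-2}+D,\qquad\max_M|\mathrm{Rm}|\gtrsim A^{-1}.$$
*Every ball of radius $r\le1$ has volume $\gtrsim r^4$.*

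*Proof.* By (B.1) and the boundedness of $F$, $F'$ and $X$,
$$C|\mathrm{Rm}|\lesssim|F-1|+|F'|+|F''|+|Y'|+|Y|/F+\mathbf 1_{|x|\le1}.$$
By (3.4), $\|e^{-z}\|_\sharp^2\lesssim A^{-1}$. So (3.7) and (3.9) give $\|C|\mathrm{Rm}|\|_\sharp^2\lesssim A^{-1}+D^{1/2}$. The first claim follows, since $\int_M|\mathrm{Rm}|^4dV\le\pi^2\|C|\mathrm{Rm}|\|_\sharp^4$. The second holds because, by (B.1), the tangent planes of $\Sigma$ have sectional curvature $4/A$.

Let $\hat g$ be the complete, asymptotically cylindrical metric (2.1) with $F=F_0$ and $C=1$. Then $g\asymp C\hat g$, and by (3.4) the function $C$ changes by a bounded factor on unit $\hat g$-balls. This proves the volume bound for a ball with center $p$ and radius $r\le C(p)^{1/2}$.

In general, fix a small absolute $c>0$. Move radially from $p$ towards $z=L$, and stop at the first point $p'$ with $C(p')^{1/2}\ge cr$. By (3.5) this path has length $\lesssim cr$. So the ball of radius $cr$ about $p'$ lies in the given ball, and the previous case applies to it. ∎

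*Proof of Theorem 1.2.* Constants may now depend on the solution. Write $K(t)=\max_M|\mathrm{Rm}|$. By Theorem 5.2, $\int_0^TD\,dt<\infty$. We record two consequences.

First, fix $b\in C_c^\infty(0,1)$ with $b\ge0$ and $\int b=1$, and let $\bar A=\int Cb\asymp A$. By (4.1),
$$\Big|\frac{d\bar A}{dt}\Big|=\Big|\int C\big((\gamma+\psi)b+Vb'\big)\Big|\lesssim1+D^{1/2}.$$
Hence, for $t_1<t_2<T$,
$$|\bar A(t_2)-\bar A(t_1)|=o\big((t_2-t_1)^{1/2}\big)\qquad\text{as }t_1\to T. \tag{6.1}$$

Second, suppose that $t_i\to T$, $K_i\to\infty$, and $K\lesssim K_i$ on $[t_i-2K_i^{-2},t_i]$. The integral of $D$ over this interval tends to zero. So we can choose $t_i'\le t_i$ with
$$t_i-t_i'=o(K_i^{-2}),\qquad D(t_i')=o(K_i^2). \tag{6.2}$$
By (L1), $|\nabla^j\mathrm{Rm}|\le c_jK_i^{1+j/2}$ on $[t_i',t_i]$. Thus $|\partial_tg|\lesssim K_i^2$ and $|\partial_t\mathrm{Rm}|\lesssim K_i^3$ there. It follows that $g(t_i')$ and $g(t_i)$ are $(1+o(1))$-bi-Lipschitz, and that $K(t_i')=K(t_i)+o(K_i)$.

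*Part 1.* Suppose that $K\bar A$ is unbounded. Choose $t_i\to T$ at which $K\bar A$ attains its maximum over $[0,t_i]$, with these maxima tending to infinity. Put $K_i=K(t_i)$. By (6.1), $\bar A$ varies by $o(K_i^{-1})=o(\bar A(t_i))$ on $[t_i-2K_i^{-2},t_i]$, so $K\le2K_i$ there.

Choose $t_i'$ as in (6.2). At time $t_i'$ we have $|\mathrm{Rm}|\ge K_i/2$ on a ball of radius comparable to $K_i^{-1/2}$. Lemma 6.1 gives
$$K_i^2\lesssim\bar A(t_i)^{-2}+D(t_i')=o(K_i^2),$$
which is a contradiction. Together with Lemma 6.1, this shows that $K\asymp A^{-1}$.

By (6.1), $\bar A$ has a limit as $t\to T$, and by (L2) the limit is zero. Letting $t_2\to T$ in (6.1) gives $A=o\big((T-t)^{1/2}\big)$. We also note that $L\to\infty$, since $a^{1+\nu}\lesssim A$.

*Part 2.* Let $t_i\to T$ and $K_i=A(t_i)^{-1}$. By Part 1 and (6.1), we may choose $t_i'$ as in (6.2). At time $t_i'$, on any fixed bounded $z$-interval, (3.7) and (3.9) give
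$$|k|/F+|\beta|\lesssim\big(A^2(1+D)\big)^{1/4}\longrightarrow0 .$$
Thus $F/F_0\to1$ and $C/A\to e^z$ locally uniformly. The rescaled metrics at the times $t_i'$, and hence those at the times $t_i$, converge to the Burns metric in the pointed Lipschitz sense. Their curvature and all its derivatives are bounded, and they are noncollapsed by Lemma 6.1. By the Cheeger–Gromov compactness theorem the convergence is smooth.

*Part 3.* By Theorem 5.2, (3.1) and $\varpi\lesssim e^{-|x|}$,
$$\tfrac12\rho\delta\le\int k\varpi\lesssim\int e^{-|x|/2}|P| .$$
Since $\|P\|\le\delta$, there is a fixed $x_0>0$ for which $\|P\|_{L^2(x\ge-x_0)}$ is bounded below uniformly in $t$. Also $F'\asymp1$ on $[0,1]$. By (2.2), each of the sets $\{z\le1\}$ and $\{z\ge L-x_0\}$ therefore carries a definite amount of Weyl energy.

Let $v$ equal $0$ on the first set and $1$ on the second, and let it be linear in $z$ in between. Then
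$$\int_M|dv|^4\,dV=16\pi^2\int F^2v'^4\lesssim(L-x_0-1)^{-3}\longrightarrow0 .$$
This integral and the two Weyl energies are conformally invariant. Along a $C^2$-convergent sequence of conformal representatives, $|W|$ would be bounded, so both sets would have volume bounded below. The Poincaré inequality would then bound $\int_M|dv|^4dV$ from below, which is a contradiction. ∎

## Appendix A. The weight near the line

We construct the function $\Omega$ in (5.1). In the variable $y=F_0\in[0,1)$, the equation is the hypergeometric equation
$$y(1-y)\Omega_{yy}+(2-3y)\Omega_y-\tfrac23\Omega=0 .$$
It has the solution $\Omega=\sum_{j\ge0}b_jy^j$, where $b_0>0$ and
$$b_{j+1}=\frac{j^2+2j+2/3}{(j+1)(j+2)}\,b_j .$$
The series has radius of convergence $1$ and positive coefficients. So $\Omega$ is smooth, positive and increasing for $z\ge0$. Integrating the equation gives
$$F_0^2\Omega'=\tfrac13\int_0^z(F_0^2)'\,\Omega. \tag{A.1}$$
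Hence $\frac13\Omega(0)\le\Omega'\le\frac13\Omega$, and $\Omega\le\Omega(0)e^{z/3}$. The integral in (A.1) therefore converges as $z\to\infty$, and $\Omega'$ has a positive limit. Choose $b_0$ so that this limit is $1$. Then $\Omega'\asymp1$ and $\Omega\lesssim1+z$. Now (A.1) gives $|\Omega'-1|\lesssim(1+z)e^{-z}$, and the differential equation gives the same bound for $\Omega''$.

## Appendix B. Curvature formulæ

Use the orthonormal coframe $dr$, $f_1\eta_1$, $f_2\eta_2$, $f_2\eta_3$, indexed by $0,1,2,3$. The sectional curvatures of the coordinate planes are
$$\begin{gathered}
K_{01}=-\frac{\partial_r^2f_1}{f_1},\qquad K_{02}=K_{03}=-\frac{\partial_r^2f_2}{f_2},\\
K_{12}=K_{13}=\frac{f_1^2}{f_2^4}-\frac{\partial_rf_1\,\partial_rf_2}{f_1f_2},\qquad K_{23}=\frac{4-3f_1^2f_2^{-2}-(\partial_rf_2)^2}{f_2^2}.
\end{gathered}$$
The only other nonzero components have four distinct indices. Up to an overall sign, they are $\mathrm{Rm}_{0123}=-2\,\mathrm{Rm}_{0231}=-2\,\mathrm{Rm}_{0312}=2f_2^{-1}\partial_r(f_1/f_2)$.

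Since $\partial_r=2(F/C)^{1/2}\partial_z$, we have $\partial_rf_1=F'+F-2X$ and $\partial_rf_2=F^{1/2}(1-2\beta)$. Therefore
$$\begin{gathered}
CK_{01}=-2(F''+F'-2X'),\qquad CK_{02}=4X'-(1+2\beta)F',\\
CK_{12}=4X(1-\beta)-(1-2\beta)F',\qquad CK_{23}=4(1-F)+4X(1-\beta),\\
C\,\mathrm{Rm}_{0123}=\pm2F'.
\end{gathered} \tag{B.1}$$
Substituting in $S=2(K_{01}+2K_{02}+2K_{12}+K_{23})$ gives the first formula in (2.2).

Each half of the Weyl operator has eigenvalues $\alpha,-\alpha/2,-\alpha/2$, where
$$\alpha=\tfrac12(K_{01}+K_{23})\pm\mathrm{Rm}_{0123}-\tfrac1{12}S,$$
and contributes $6\alpha^2$ to $|W|^2$. By (B.1), the two values of $C\alpha$ are $-\frac23P$ and $-\frac23(P-6F')$. This gives the second formula in (2.2).

## References

[BGIM] E. Bahuaud, C. Guenther, J. Isenberg and R. Mazzeo, *Linear and nonlinear stability for the Bach flow, I*, arXiv:2508.06633.

[BH1] E. Bahuaud and D. Helliwell, *Short-time existence for some higher-order geometric flows*, Comm. Partial Differential Equations 36 (2011).

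[BH2] E. Bahuaud and D. Helliwell, *Uniqueness for some higher-order geometric flows*, Bull. Lond. Math. Soc. 47 (2015).

[BHK] J. B. van den Berg, J. Hulshof and J. R. King, *Formal asymptotics of bubbling in the harmonic map heat flow*, SIAM J. Appl. Math. 63 (2003).

[Bo] V. Bour, *Fourth order curvature flows and geometric applications*, arXiv:1012.0342.

[CDY] K.-C. Chang, W.-Y. Ding and R. Ye, *Finite-time blow-up of the heat flow of harmonic maps from surfaces*, J. Differential Geom. 36 (1992).

[CKY] J. Chen, X. Kang and W. Yuan, *A geometric flow associated to $Q$-curvature*, arXiv:2610.02993.

[CLQ] J. Chen, P. Lu and J. Qing, *Conformal Bach flow*, arXiv:2104.08968.

[De] A. Derdziński, *Self-dual Kähler manifolds and Einstein manifolds of dimension four*, Compositio Math. 49 (1983).

[He] D. Helliwell, *Bach flow on homogeneous products*, arXiv:1803.07733.

[KO] D. Kim and T. Ozuch, *Blowdowns along Ricci flow in dimension four*, arXiv:2611.00139.

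[Lo] C. Lopez, *Ambient obstruction flow*, Trans. Amer. Math. Soc. 370 (2018); arXiv:1506.01979.

[LY] L. Liu and H. Yin, *On the finite time blow-up of biharmonic map flow in dimension four*, arXiv:1401.6274.

[Ma] D. Máximo, *On the blow-up of four dimensional Ricci flow singularities*, arXiv:1204.5967.

[NW] K. Naff and B. Weber, *Canonical metrics and ambiKähler structures on 4-manifolds with $U(2)$ symmetry*, arXiv:2111.11150.

[O] OpenAI, *A finite-time singularity of Calabi flow on projective space*, preprint, 2026, github.com/openai/math.

[RS] P. Raphaël and R. Schweyer, *Stable blow up dynamics for the 1-corotational energy critical harmonic heat flow*, arXiv:1106.0914.

[St] J. Streets, *Collapsing in the $L^2$ curvature flow*, arXiv:1201.1266.

[Th] A. Thompson, *Bach flow of simply connected nilmanifolds*, arXiv:2203.11456.

[Wa] A. Waldron, *Long-time existence for Yang–Mills flow*, Invent. Math. 217 (2019).
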